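\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Coulomb and vortex systems driven by fBm]{Propagation of Chaos for Coulomb and Vortex Systems Driven by Fractional Brownian Motion, Beyond the Scaling Threshold}
\author{Claude}
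\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study mean field particle systems with independent fractional Brownian noises and a pair force of size $|x|^{-a}$ on $\R^d$, where $a\le d-1$. Propagation of chaos was known for Hurst parameters $H<1/(2a+2)$, and scaling suggests that regularization by noise stops at $H=1/(a+1)$. We obtain the optimal rate $N^{-1/2}$ for all such forces up to and including this threshold. We then remove the restriction on $H\in(0,1)$ altogether for repulsive Coulomb and Riesz forces with $a\ge1$, and for point vortices. For the Coulomb gas in dimensions two and three, trajectories converge at rate $N^{-1/2}$ for every $H$. In dimension $d\ge4$ the exponent drops to $1/(d-1/H)$ when $H>1/(d-2)$, and we show that this exponent is sharp.\\[1ex]
\textbf{MSC2020 Subject Classification:} 60H10, 82C22, 60G22, 60H50, 76M23.
\end{abstract}

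\maketitle

\section{Introduction}

Let $d\ge2$ and $H\in(0,1)$. This paper concerns the system of $N\ge2$ particles in $\R^d$
\begin{equation}\label{eq:IPS}
X^i_t=X^i_0+\frac1{N-1}\sum_{j\ne i}\int_0^tK^\varepsilon(X^i_s-X^j_s)\dd s+W^i_t,\qquad i=1,\dots,N.
\end{equation}
The $W^i$ are independent fractional Brownian motions (fBm) of Hurst parameter $H$, and the $X_0^i$ are i.i.d.\ and independent of them. The force $K$ is singular at the origin: for some $a\in(0,d-1]$,
\begin{equation}\label{eq:K}
|\nabla^kK(x)|\le C_K|x|^{-a-k},\qquad x\ne0,\quad k=0,1,2.
\end{equation}
The endpoint $a=d-1$ contains the Coulomb and Biot--Savart kernels. We set $K^0=K$ and $K^\varepsilon=(1-\chi(\cdot/\varepsilon))K$, where $\chi$ is smooth, radial, nonincreasing in $|x|$, equal to $1$ on $B(0,1)$ and zero outside $B(0,2)$.

As $N\to\infty$, the empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{X^i_t}$ should approach the law of the McKean--Vlasov process
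\begin{equation}\label{eq:MKV}
\bar X_t=X_0+\int_0^t(K*\bar\mu_s)(\bar X_s)\dd s+W_t,\qquad\bar\mu_t=\mathcal L(\bar X_t).
\end{equation}
We call a weak solution of \eqref{eq:MKV} \emph{regular} on $[0,T]$ if $\sup_{t\le T}\sup_x\E|\bar X_t-x|^{-a}<\infty$. Given a solution, we take independent copies $(\bar X^i,X^i_0,W^i)$ and use their data in \eqref{eq:IPS}.

For $H\neq1/2$ there is no Fokker--Planck equation, and the PDE methods for singular forces are unavailable. Galeati, L\^e and Mayorcas \cite{GLM} used regularization by noise instead. Their theorem gives propagation of chaos at rate $N^{-1/2}$ for $H<1/(2a+2)$. This means $H<1/(2d)$ for Coulomb forces and $H<1/4$ for vortices. The natural limit of that approach is determined by
\[
\sigma:=a+1-\frac1H .
\]
Indeed, the noise covers a distance $r$ in time $r^{1/H}$, during which a force $r^{-a}$ causes a displacement $r^{1-\sigma}$. So the noise dominates at small scales exactly when $\sigma<0$. Equation \eqref{eq:MKV} was solved in this subcritical regime in \cite{AGRT}, and propagation of chaos there is listed as an open problem in \cite{GLM}.

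We solve that problem for the kernels \eqref{eq:K}. More importantly, we show that $\sigma=0$ is no barrier for the Coulomb gas or for vortices.

\begin{thm}\label{thm:main}
Let $X_0$ have a bounded density and let $K$ satisfy \eqref{eq:K}. Assume one of the following:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $\sigma\le0$ and $\varepsilon\in(0,1/N]$ is arbitrary;
\item $\sigma>0$, $a\ge1$, $K(x)=x/|x|^{a+1}$ and $\varepsilon=0$.
\end{enumerate}
Then the following hold.
\begin{enumerate}[label=\roman*)]
\item System \eqref{eq:IPS} has a unique global strong solution. In case \textup{(B)} there are no collisions.
\item Equation \eqref{eq:MKV} has at most one regular solution on $[0,T]$. One exists if $T$ is small. It exists for every $T$ if $\sigma<0$ or $\operatorname{div}K\ge0$, and in particular in case \textup{(B)}.
\item Let $\bar X$ be regular on $[0,T]$, and let $\nu\in(0,1/2]$ satisfy $\nu\sigma<1$. For every $m\in[1,\infty)$ there is $C$, independent of $N$ and $\varepsilon$, such that for all $\varphi\in W^{1,\infty}(\R^d)$
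\begin{align}
\Big\|1\wedge\sup_{t\le T}|X^1_t-\bar X^1_t|\Big\|_{L^m_\omega}&\le CN^{-\nu},\label{eq:poc}\\
\Big\|\sup_{t\le T}|\br{\varphi,\mu^N_t-\bar\mu_t}|\Big\|_{L^m_\omega}&\le C\|\varphi\|_{W^{1,\infty}}N^{-\nu}.\label{eq:mfc}
\end{align}
\item In case \textup{(B)}, if $\nu\sigma>1$ then \eqref{eq:poc} is false for all large $m$.
\end{enumerate}
\end{thm}

Vortices with $H\le1/2$ fall under (A). For $H>1/2$ they are supercritical and not repulsive, and a different proof is needed.

\begin{thm}\label{thm:vortex}
Let $d=2$, $K(x)=x^\perp/|x|^2$, $H\in(0,1)$, $T<\infty$ and $\varepsilon=\varepsilon_N\in(0,1/N]$. Let $X_0$ have a density $\rho_0>0$ with $\nabla\log\rho_0\in C^2_b$. Then \eqref{eq:MKV} has a regular solution with the following property. For each $\eta>0$ there is $C$ such that, for all large $N$:
\begin{enumerate}[label=\roman*)]
\item For all $t\le T$ and Borel sets $A\subset\R^{2N}$,
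\[
\PP\big((X^1_t,\dots,X^N_t)\in A\big)\le\eta+C\bar\mu_t^{\otimes N}(A).
\]
In particular, for each $t$ and each bounded Borel $\varphi$, we have $|\br{\varphi,\mu^N_t-\bar\mu_t}|\le C\|\varphi\|_\infty N^{-1/2}$ with probability at least $1-2\eta$.
\item With probability at least $1-\eta$, $\ \sup_{t\le T}|X^1_t-\bar X^1_t|\le C(N^{-1}\log N)^{1/2}$.
\end{enumerate}
If $H>1/2$, the system with $\varepsilon=0$ has a collision-free solution on $[0,T]$ with probability tending to one, and i), ii) hold for it as well.
\end{thm}

\begin{rem}
In case (A) the cutoff only serves to define the dynamics. The estimates are uniform in $\varepsilon$, so they pass to every limit in law as $\varepsilon\to0$ with $N$ fixed. For $\sigma<0$ such limits exist and solve the system without cutoff; see Remark~\ref{rem:limit}.
\end{rem}

\begin{rem}
The rate $N^{-1/2}$ in \eqref{eq:mfc} cannot be improved even at $t=0$. Our results do not contain those of \cite{GLM}, which allow arbitrary initial laws, distributional kernels and $H>1$.
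\end{rem}

\begin{ex}[Coulomb Gas]
Let $K(x)=x/|x|^d$, so that $\sigma=d-1/H$. Theorem~\ref{thm:main} applies for all $d\ge2$, $H\in(0,1)$ and $T$. The rate is $N^{-1/2}$ whenever $(d-2)H<1$, hence always for $d=2,3$. Otherwise, the supremum of the exponents $\nu$ for which \eqref{eq:poc} holds for all $m$ equals $1/(d-1/H)$. For Brownian particles with $d\ge4$ this is $1/(d-2)$.
\end{ex}

\begin{ex}[Newtonian Attraction]
For $K(x)=-\lambda x/|x|^d$ with any $\lambda>0$, we obtain the rate $N^{-1/2}$ on every time interval if $H<1/d$. If $H=1/d$, we obtain it for as long as the regular solution exists.
\end{ex}

\subsection{Main Ideas of the Proof}

The scaling argument above ignores that each pair interacts with strength $1/N$. When $\sigma>0$, a single neighbour beats the noise only at distances below
\[
r_N:=(N-1)^{-1/\sigma}.
\]
This is much smaller than the typical spacing $N^{-1/d}$. The system is therefore supercritical only inside small clusters of boundedly many particles.

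We show that such clusters dissolve quickly. Repulsion separates the particles to distance of order $r_N$, from any initial configuration. From there the noise has a fixed positive chance of carrying them apart for good, because $\sigma>0$ forces $Hd>1$. Hence the drift is negligible compared with the noise slightly above the scale $r_N$. This gives bounds on the time that pairs spend close together, and these in turn bound the drift at larger scales.

To compare $X^i$ with $\bar X^i$, we treat the force at distances below about $N^{-\nu}$ as a source term. At the Coulomb exponent, each remaining dyadic scale $r$ would contribute a constant to the Lipschitz norm, and Gr\"onwall's lemma would lose a power of $N$. Conditioning on a slightly earlier time gains a factor $r^c$ and makes the scales summable.

For vortices we freeze the noises and use Liouville's theorem. The log-likelihood ratio with respect to the product law is then explicit along trajectories. Until it reaches a level $M$, every one-time expectation is at most $e^M$ times its value for independent particles. Its time derivative is a $U$-statistic with logarithmically divergent variance, and the divergence disappears after integration in time.

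\subsection{Context and Wider Literature}

The coupling goes back to Sznitman \cite{Sz}. Lipschitz forces with arbitrary additive noise are treated in \cite{CDFM}. The condition in \cite{GLM} is the Catellier--Gubinelli threshold \cite{CG}. For a single SDE with integrable drift, weak existence in the subcritical regime is proved in \cite{BLMy}. Strong well-posedness, under further restrictions and for $H<1/2$, is proved in \cite{BLMa}. We know of no earlier mean field limit for \eqref{eq:IPS} with $H\ne1/2$ and $\sigma\ge0$.

For Brownian or zero noise, vortices are treated in \cite{FHM,JW} and Coulomb forces in \cite{Se,BJW}, by entropy and modulated energy methods. Convergence of the trajectories of the Brownian Coulomb gas in $\R^3$ was obtained recently in \cite{LL}, without a rate. Theorem~\ref{thm:main} gives the rate $N^{-1/2}$ in that setting too.

Several of our tools have predecessors. Stopping when the coupled systems separate, and splitting the force by distance, are standard in kinetic theory \cite{HJ,LP}. It\^o calculus for the prediction $s\mapsto\E_sW_t$ is developed in \cite{VZ}. The conditioning in Lemma~\ref{lem:stab} is a one-step form of shifted stochastic sewing \cite{Le,Ge}. The two cancellations of the $U$-statistic in Section~\ref{sec:vortex} are those of \cite{JW}, and second-chaos limits of likelihood ratios are classical for smooth interactions \cite{BZ}. Square integrable forces are handled by duality in \cite{BDJ}. The planar Coulomb force is reached for Vlasov dynamics in \cite{DJ,NN}. Our decorrelation in time plays the role that velocity averaging plays in \cite{DJ}.

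\subsection{Further Directions and Open Problems}

We do not treat attractive forces with $\sigma>0$. For Newtonian attraction and $H>1/d$, we expect a positive fraction of the particles to merge, so that \eqref{eq:MKV} is not the limit; we have not proved this. Also left open are the range $d-1<a<d$, the endpoint $\nu\sigma=1$, and Theorem~\ref{thm:vortex} for merely bounded $\rho_0$ when $H>1/2$.

\subsection{Structure of the Paper}

Section~\ref{sec:prelim} contains a small ball estimate and the construction of $\bar X$. Section~\ref{sec:cluster} studies repulsive clusters. Section~\ref{sec:apriori} derives a priori bounds for \eqref{eq:IPS}. Theorems~\ref{thm:main} and~\ref{thm:vortex} are proved in Sections~\ref{sec:main} and~\ref{sec:vortex}.

\subsection{Notation, Conventions and Setup}

\begin{itemize}[leftmargin=6mm]
\item We write $f_{s,t}=f_t-f_s$, $f^{ij}=f^i-f^j$, $\E_s=\E[\,\cdot\,|\cF_s]$ and $\PP_s=\PP(\,\cdot\,|\cF_s)$. Sums over $j$ omit $j=i$.
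\item Constants $C$ and $c>0$ may change from line to line. They never depend on $N$ or $\varepsilon$. We may always assume that $N$ is large.
\item An event is \emph{likely} if its complement has probability at most $C_kN^{-k}$ for every $k$. An intersection of polynomially many uniformly likely events is likely.
\item Sums over $r$ are dyadic. We set $\chi_r=\chi(\cdot/2r)-\chi(\cdot/r)$ and $K_r=\chi_rK$. Thus $K_r$ is supported in $\{r\le|x|\le4r\}$ and $|\nabla^kK_r|\le Cr^{-a-k}$ for $k\le2$.
\item Gaussian tail bounds for suprema and H\"older seminorms of Gaussian processes are used without comment.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Fractional Brownian motion and small balls}

An $\FF$-fBm is a process of the form
\[
W_t=c_H\int_{-\infty}^t\big[(t-u)^{H-1/2}-(-u)_+^{H-1/2}\big]\dd B_u .
\]
Here $B$ is a two-sided Brownian motion, which is $\cF_0$-measurable at negative times and an $\FF$-Brownian motion at positive times. Initial data are independent of $B$. For $0\le s<t$, the vector $W_t-\E_sW_t$ is Gaussian and independent of $\cF_s$, with covariance $c(t-s)^{2H}I$. Each copy $(\bar X^j,B^j)$ has its own filtration $\FF^j$, and $\FF$ is generated by these independent filtrations.

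\begin{lem}\label{lem:ball}
Let $W$ be an $\FF$-fBm in $\R^D$, let $\theta$ be adapted and absolutely continuous, and let $Y=\theta+W$. For $p\in(0,D)$ there is $C_0=C_0(D,p,H)$ such that, for $s<t$ and $r>0$,
\[
\E_s\big[(r+|Y_t|)^{-p}e^{-C_0\cI}\big]\le C_0\big(|\theta_s+\E_sW_t|+(t-s)^H\big)^{-p},\qquad
\cI:=\int_s^t\frac{|\dot\theta_u|\dd u}{r+(t-u)^H}.
\]
\end{lem}

\begin{proof}
Let $f(y)=(r^2+|y|^2)^{-p/2}$ and $v_u(y)=\E f(y+W_t-\E_uW_t)$. Since $p<D$, the function $v_u(y)$ is comparable to $(|y|+r+(t-u)^H)^{-p}$. Differentiate $f$ if $r\ge(t-u)^H$, and the Gaussian density otherwise. This gives $|\nabla v_u|\le C_0v_u/(r+(t-u)^H)$.

Put $\xi_u=\theta_u+\E_uW_t$. By It\^o's formula, $v_u(\xi_u)-\int_s^u\nabla v(\xi)\cdot\dot\theta$ is a local martingale. Hence $v_u(\xi_u)\exp(-C_0\int_s^u|\dot\theta_w|(r+(t-w)^H)^{-1}\dd w)$ is a nonnegative supermartingale. Compare its values at $u=s$ and $u=t$.
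\end{proof}

Suppose that $\theta_0$ has a bounded density and is independent of $B$. Let $h\le1$ and $s=(t-h)_+$. Taking expectations in Lemma~\ref{lem:ball} gives
\begin{equation}\label{eq:ball}
\E\big[(r+|Y_t|)^{-p}\one_{\cI\le1}\big]\le C\ \text{ if }t\le h,\qquad
\E\big[(r+|Y_t|)^{-p}\one_{\cI\le1}\big]\le Ch^{-pH}\ \text{ for all }t.
\end{equation}

We also use Khasminskii's lemma. If $f\ge0$ is adapted and $\E_u\int_u^tf\le b$ for all $u\in[s,t]$, then
\begin{equation}\label{eq:khas}
\E_s\Big(\int_s^tf\Big)^k\le k!\,b^{k-1}\,\E_s\!\int_s^tf,\qquad
\E_s\exp\int_s^tf\le\frac1{1-b}\quad\text{if }b<1.
\end{equation}
This follows by ordering the $k$ times and conditioning successively. The same holds for sums in discrete time.

\subsection{The McKean--Vlasov equation}

A regular solution has bounded drift. By Lemma~\ref{lem:ball}, for every $p\in(0,d)$ it satisfies
\begin{equation}\label{eq:twin}
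\bar\mu_t(B(x,r))\le Cr^p,\qquad\PP_s(|\bar X_t-x|\le r)\le Cr^p(t-s)^{-pH}.
\end{equation}

\begin{lem}\label{lem:MKV}
Let $X_0$ have a bounded density. A regular solution exists for small $T$, and for all $T$ if $\sigma<0$ or $\operatorname{div}K\ge0$.
\end{lem}

\begin{proof}
Convolve $K$ with a mollifier. The resulting Lipschitz equation has a solution $\bar X'$ \cite{CDFM}, and $\bar X'_t$ has a bounded density. So $\Lambda(t)=\sup_{s\le t}\sup_x\E|\bar X'_s-x|^{-a}$ is finite and continuous, and the drift is at most $C_K\Lambda(t)$ on $[0,t]$.

Apply \eqref{eq:ball} with $p=a$, $r\to0$ and $h^{1-H}=1\wedge(c/\Lambda(t))$. We get $\Lambda(t)\le C$ as long as $t\le1$ and $\Lambda(t)t^{1-H}\le c$. In general we get $\Lambda(t)\le C(1+\Lambda(t)^{aH/(1-H)})$. Hence $\Lambda$ is bounded uniformly in the mollifier for small times, and for all times if $\sigma<0$. If $\operatorname{div}K\ge0$, the flow expands volume for each noise path. The density is then bounded by the supremum of the initial density, and $\Lambda$ is again bounded for all times.

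In each case the drifts are uniformly bounded. So the laws of $(\bar X',B)$ are tight and \eqref{eq:twin} holds uniformly. Using \eqref{eq:twin} with $p>a$, along a convergent subsequence the drift fields converge uniformly in space at each time. The limit is a regular solution.
\end{proof}

\section{Repulsive clusters}\label{sec:cluster}

In this section we assume (B), so that $Hd\ge H(a+1)>1$. Fix $H'\in(1/(a+1),H)$ and $n\ge2$. Constants may depend on $n$. We consider
\begin{equation}\label{eq:cluster}
Y^i_t=Y^i_0+\sum_{j\le n}\int_0^tK(Y^{ij}_s)\dd s+w^i_t,\quad i\le n,\qquad\fd_t:=\min_{i\ne j}|Y^{ij}_t|,
\end{equation}
with $\fd_0>0$. All bounds are uniform in the initial configuration.

\subsection{A pathwise estimate}

\begin{lem}\label{lem:path}
Let $w$ have $H'$-H\"older seminorm at most $M\ge1$ on $[0,1]$. Then \eqref{eq:cluster} has a unique solution on $[0,1]$, without collisions. Moreover $\int_0^1\fd_t^{-a}\dd t\le CM^C$ and $\fd_1\ge\fd_*(M)$, for some $\fd_*(M)\in(0,1)$.
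\end{lem}

\begin{proof}
Let $g(r)=\int_r^\infty\chi(v)v^{-a}\dd v$ and $\cE(y)=\sum_{i<j}g(|y^{ij}|)$. The drift is $-\nabla\cE$ plus a bounded term, which we absorb into $w$. We extend $w$ constantly after time $1$.

Let $y$ have minimal distance $r\le1$, attained by the pair $(i,j)$. Then
\begin{equation}\label{eq:loj}
cr^{-a}\le|\nabla\cE(y)|\le Cr^{-a},\qquad|\nabla^2\cE(y)|\le Cr^{-a-1}.
\end{equation}
For the lower bound, set $v=y^{ij}/r$ and sum $-v\cdot\nabla_l\cE$ over all $l$ with $v\cdot y^l\ge v\cdot y^i$. Forces within this set cancel. All other terms are nonnegative, and the pair $(i,j)$ contributes $r^{-a}$.

Choose $c_1$ small and then $c_2$ small. Starting from $t_0=0$, define
\[
\bar r=c_2M^{-1/((a+1)H'-1)},\qquad r_k=\fd_{t_k}\wedge\bar r,\qquad t_{k+1}=t_k+c_1r_k^{a+1}.
\]
During step $k$ the driver moves by at most $c_1^2r_k$. By continuity, each particle moves by at most $Cc_1r_k\le r_k/4$. So $\fd\ge r_k/2$ during the step, and the step contributes at most $Cr_k$ to $\int\fd^{-a}$.

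Call the step \emph{short} if $\fd_{t_k}\le\bar r$, and \emph{long} otherwise. For a short step, \eqref{eq:loj} gives $Y_{t_k,t_{k+1}}=-c_1r_k^{a+1}\nabla\cE(Y_{t_k})+O(c_1^2r_k)$. Writing $\cE_k=\cE(Y_{t_k})$, Taylor's formula yields
\[
\cE_{k+1}\le\cE_k-(cc_1-Cc_1^2)r_k^{1-a}\le\cE_k-c'r_k^{1-a}.
\]
Since $a\ge1$ and $\cE\ge0$, every run of consecutive short steps is finite. Also $g(r_k)\ge\cE_k/n^2$. Summing over a run,
\[
\sum r_k\le C\sum r_k^a(\cE_k-\cE_{k+1})\le C\int_0^\infty g^{-1}(E/n^2)^a\dd E=Cn^2\int_0^2r^a|g'(r)|\dd r\le C.
\]
At most $1+C\bar r^{-a-1}$ long steps start in $[0,1]$. Thus time $1$ is reached in finitely many steps, and the integral bound holds.

Finally, a run lasts at most $C\bar r^a\le1/2$. So time $1$ lies in a long step, or in a run that follows a long step. In the second case $g(r_k)\le\cE_k\le n^2g(\bar r/2)$ throughout the run. Since $g(0+)=\infty$, this bounds $\fd_1$ from below.
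\end{proof}

\subsection{Escape}

Lemma~\ref{lem:path} allows $\int_0^U\fd^{-a}$ to grow linearly in $U$. For random drivers it grows more slowly than the noise itself.

\begin{lem}\label{lem:escape}
Let $w$ be an $\FF$-fBm in $\R^{nd}$, let $U\ge1$, and let $e$ be progressively measurable with $|e|\le U^{-2}$. Let $Y$ solve \eqref{eq:cluster} with driver $w+\int_0^\cdot e$ and $\cF_0$-measurable $Y_0$. Then, for every $k$,
\[
\PP\Big(\int_0^U\fd_t^{-a}\dd t>U^{H'}\Big)\le C_kU^{-k}.
\]
\end{lem}

\begin{proof}
We may take $U$ large. Since $(a+1)H'>1$ and $Hd>1$, we can fix exponents with
\[
(1-aH')_+<\vartheta<H',\qquad\max\{H',\,1-d(H-H')\}<\lambda<H'/H.
\]
Let $L=U^\eta$, where $\eta>0$ satisfies $3\eta<\vartheta<H'-\eta$. Call a time $s$ \emph{calm} if
\[
|\partial_v\E_sw_{s+v}|\le v^{H'-\lambda}\quad\text{for all }v\ge L/2.
\]
This event belongs to $\cF_s$. The Gaussian process on the left is smooth for $v>0$ and self-similar of index $H-1<H'-\lambda$. So all multiples of $L$ in $[0,U]$ are calm, except with probability $C_kU^{-k}$.

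\emph{Step 1: the noise can separate the particles.} We construct $c>0$ and $f:[0,\infty)\to[c,\infty)$, independent of $U$, such that
\begin{equation}\label{eq:f}
2n\int_0^u(f/2)^{-a}\le f(u)/4,\qquad\int_0^uf^{-a}\le C(1+u)^\vartheta,
\end{equation}
and such that, if $s$ is calm and $s'=s+L$,
\begin{equation}\label{eq:flight}
\PP_s\big(|Y^{ij}_{s'}+w^{ij}_{s',s'+u}|\ge f(u)\ \text{for all }u\ge0,\ i\ne j\big)\ge c.
\end{equation}

Under $\PP_s$, the path $w$ on $[s'-1,\infty)$ is a $1$-Lipschitz function plus a centred Gaussian process whose increments have no larger variance than those of fBm. By Lemma~\ref{lem:path} on $[s'-1,s']$, there is a constant $\fd_*$ with $\PP_s(\fd_{s'}\ge\fd_*)\ge9/10$. On this event, choose an $\cF_{s'}$-measurable unit vector $\mathbf v$ with $|\mathbf v\cdot Y^{ij}_{s'}|\ge2c_3$ for all $i\neq j$. This is possible for a small constant $c_3$, since each pair excludes only a thin band of the sphere. Let $k_i\in\{1,\dots,n\}$ be the rank of $\mathbf v\cdot Y^i_{s'}$ in increasing order. For a constant $M$ to be chosen, set
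\[
\phi^i(u)=Mk_i(u\wedge1)\mathbf v,\qquad Z_u=Y_{s'}+w_{s',s'+u}+\phi(u),
\]
with $\phi=0$ if $\fd_{s'}<\fd_*$.

For $l\ge0$, cut $[2^l,2^{l+1}]$ into $\lceil2^{l(1-\lambda)}\rceil$ equal intervals. At each endpoint $u$, conditioning on $\cF_{s'}$ gives
\[
\PP_s(|Z^{ij}_u|\le10\cdot2^{lH'})\le C2^{-ld(H-H')}.
\]
On each interval $\phi$ is constant, and $\E_sw$ oscillates by at most $2^{lH'}$ because $s$ is calm. The centred part oscillates by at most $2^{lH'}$, except with probability $C\exp(-c\,4^{l(H'-\lambda H)})$. These probabilities are summable over all intervals. Hence there is $u_0\ge1$, \emph{independent of $M$}, such that with probability at least $9/10$
\[
|Z^{ij}_u|\ge u^{H'}\quad\text{for all }u\ge u_0,\ i\neq j.
\]
We enlarge $u_0$ so that $1+2n\int_{u_0}^u(v^{H'}/2)^{-a}\dd v\le u^{H'}/4$ for all $u\ge u_0$.

Next, there is $M_0$ such that $|w_{s',s'+u}|\le M_0u^{H'}$ on $[0,u_0]$ with probability at least $9/10$. If this holds and $\fd_{s'}\ge\fd_*$, then for large $M$
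\[
|\mathbf v\cdot Z^{ij}_u|\ge2c_3+M(u\wedge1)-2M_0u^{H'}\ge c_3+\tfrac12M(u\wedge1),\qquad u\le u_0.
\]
Let $f$ be the right-hand side on $[0,u_0)$, and let $f(u)=u^{H'}$ for $u\ge u_0$. As $M\to\infty$ we have $\int_0^{u_0}f^{-a}\to0$. So \eqref{eq:f} holds for a fixed large $M$, and $|Z^{ij}|\ge f$ for all pairs with probability at least $7/10$.

It remains to remove $\phi$. We have $u\wedge1=c_H\int_0^u(u-v)^{H-1/2}\psi(v)\dd v$, where $\psi$ is a multiple of $v^{1/2-H}-(v-1)_+^{1/2-H}$ and belongs to $L^2(\R_+)$. Thus, given $\cF_{s'}$, the shift $\phi$ has bounded Cameron--Martin norm. The Cameron--Martin formula and the Cauchy--Schwarz inequality give \eqref{eq:flight}.

\emph{Step 2: flights.} Suppose that the inequalities in \eqref{eq:flight} hold on $[0,u_1)$, with $u_1\le U$. Then $\fd_{s'+u}\ge f(u)-\Delta(u)$ there, where $\Delta(u)=2n\int_0^u\fd_{s'+v}^{-a}\dd v+2/U$. As long as $\Delta(u)\le2n\int_0^u(f/2)^{-a}+3/U$, property \eqref{eq:f} gives $\fd_{s'+u}\ge f(u)/2$. This improves the assumed bound on $\Delta$ by $1/U$. By continuity $\fd_{s'+u}\ge f(u)/2$ on $[0,u_1)$. This \emph{flight} therefore contributes at most $CU^\vartheta$ to $\int\fd^{-a}$.

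\emph{Step 3: repeated trials.} Start a trial at $s=0$. A trial started at $s$ waits until $s+L$ and then follows the flight until one of the inequalities in \eqref{eq:flight} fails. The next trial starts at the first multiple of $L$ strictly after the failure. Whether a trial starts at $s$ is determined by $\cF_s$. By \eqref{eq:flight}, at most $L+1$ trials start in $[0,U]$, except with probability $C(1-c)^L+C_kU^{-k}$.

Each trial spends time at most $2L$ outside its flight. By Lemma~\ref{lem:path} and Gaussian tails, every unit interval contributes at most $L$, except with probability $C_kU^{-k}$. In total, $\int_0^U\fd^{-a}\le CL(L^2+U^\vartheta)\le U^{H'}$.
\end{proof}

\section{A priori estimates for the particle system}\label{sec:apriori}

Part i) of Theorem~\ref{thm:main} is classical in case (A). In case (B) it follows from Lemma~\ref{lem:path} with $n=N$, after a change of time. We now fix a regular solution on $[0,T]$ and $m\ge1$.

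\subsection{Scales and a stopping time}

Since $\sigma<d$, we may assume $\nu\in[1/d,1/2]$ and $\nu\sigma<1$. Put $\delta=N^{-\nu}$. In case (A) let $\ell=1/N$ and $\gamma=1/2$. In case (B) let $\ell=N^\gamma r_N$, with $\gamma>0$ so small that
\begin{equation}\label{eq:gamma}
N^{\gamma\sigma}\ell\le N^{-\gamma}\delta,\qquad N^{2\gamma/H}r_N^{1/H-1}\le N^{-\gamma}.
\end{equation}
In both cases $\ell\le N^{-\gamma}\delta$ and $N^{-1}\ell^{-\sigma_+}\le N^{-c}$. Set $\fh=\ell^{1/H}$ and $\br t=t+\fh$. Choose $q<(a+1)\wedge H^{-1}$ close to this bound, and then $c_0,\beta>0$, so that
\begin{equation}\label{eq:q}
N^{-1}\ell^{q-a-1}\le N^{-c_0},\qquad2\beta\le1-qH,\qquad\beta\le H,\qquad\ell\le\delta\,\fh^\beta.
\end{equation}

Let $\kappa>0$ be small, and set
\[
p=d-\kappa,\qquad h_*=N^{-2\kappa/(1-H)},\qquad R_*=h_*^HN^{-(1+\kappa)/p}.
\]
Fix $n\ge2$, independent of $N$, with $N^{1-\kappa n}\le\fh N^{-m}$.

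We write $A\prec B$ if $A\le CN^{C'\kappa}B$, where $C'$ does not depend on $\kappa,m,n$. In this section and the next, exponents denoted by $c$ do not depend on $\kappa,m,n$ either. Only finitely many such exponents occur. We take $\kappa$ so small that every gain $N^{-c}$ absorbs the losses hidden in $\prec$.

Define
\[
\psi^i=X^i-\bar X^i,\qquad F^i=\frac1{N-1}\sum_j|K^\varepsilon(X^{ij})|,\qquad\|f\|_t=\sup_{s\le s'\le t}\frac{|f_{s,s'}|}{\br{s'-s}^\beta}.
\]
Let $\tau$ be the infimum, capped at $T$, of the times $t$ at which one of the following fails:
\begin{enumerate}[label=(S\arabic*)]
\item $|W^i_{s,t}|\le N^\kappa\br{t-s}^H$ for all $i$ and $s\le t$;
\item $\|\psi^i\|_t\le N^\kappa\delta$ for all $i$;
\item $\int_s^tF^i\le N^{-\kappa}\br{t-s}^H$ for all $i$ and $(t-h_*)_+\le s\le t$;
\item any $n+1$ of the points $X^i_t$ have diameter greater than $R_*$.
\end{enumerate}
Since $R_*^{-d}\prec N$, these conditions imply, for $s\le t<\tau$,
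\begin{equation}\label{eq:static}
|X^i_{s,t}|\prec\br{t-s}^H,\qquad\#\{j:|X^j_t-x|\le r\}\prec1+Nr^d.
\end{equation}
We record three consequences. First, the particles at distance at least $R_*/(2n)$ from $X^i$ contribute $\prec1$ to $F^i$. Second, during a \emph{window}
\[
J_k=[k\fh,(k+1)\fh]\cap[0,\tau),
\]
every particle moves by at most $N^{-c}R_*$. Third, (S3) and a dyadic decomposition give
\begin{equation}\label{eq:I}
\int_{(t-h_*)_+}^t\frac{F^i_u\dd u}{\ell+(t-u)^H}\le CN^{-\kappa}\log N,\qquad t\le\tau.
\end{equation}
So Lemma~\ref{lem:ball} can be used with $\cI\le1$ for any bounded number of particles, when $r\ge\ell$ and $t-s\le h_*$.

\subsection{Occupation times and close encounters}

Define
\[
O^i_r(s,t)=\frac{\fh}N\,\#\Big\{(j,k):\ j\ne i,\ J_k\cap[s,t]\ne\emptyset,\ \inf_{J_k}|X^{ij}|\le r\Big\}.
\]
It dominates $N^{-1}\sum_j\int_s^t\one\{u<\tau,\ |X^{ij}_u|\le r\}\dd u$.

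\begin{lem}\label{lem:occ}
It is likely that, for all $i$, $r\ge\ell$, $s\le t\le T$ and $0\le q'\le d\wedge H^{-1}$,
\begin{equation}\label{eq:occ}
O^i_r(s,t)\prec r^d\br{t-s}+N^{-1}r^{q'}\br{t-s}^{1-q'H},
\end{equation}
and
\begin{equation}\label{eq:occ2}
O^i_r(s,t)\prec r^{a+1}\br{t-s}^{2\beta}.
\end{equation}
\end{lem}

\begin{proof}
Both bounds are trivial for $r\ge1$. It suffices to treat dyadic $r$ and $s,t\in\fh\mathbb N$, of which there are polynomially many. Let
\[
\zeta_l=\one_{l\fh<\tau}\,\#\{j\ne i:|X^{ij}_{l\fh}|\le r'\},
\]
where $r'\prec r$ is so large that $\zeta_l$ counts every $j$ with $\inf_{J_l}|X^{ij}|\le r$.

Let $k\le l$ and $u=(l-k)\fh$. By \eqref{eq:static}, only indices with $|X^{ij}_{k\fh}|\prec r+u^H$ can contribute to $\zeta_l$, and their number is $\prec1+N(r+u^H)^d$. Apply Lemma~\ref{lem:ball} to $X^{ij}/\sqrt2$ on $[l\fh-(u\wedge h_*),l\fh]$. By \eqref{eq:I}, each index contributes with $\PP_{k\fh}$-probability $\prec(1\wedge ru^{-H})^d$. Therefore
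\[
\E_{k\fh}\zeta_l\prec Nr^d+(1\wedge ru^{-H})^d.
\]
By \eqref{eq:khas} and Markov's inequality, it is likely that
\[
O^i_r(s,t)\prec r^d\br{t-s}+N^{-1}\int_0^{\br{t-s}}(1\wedge ru^{-H})^d\dd u.
\]
The integrand is at most $Cr^{q'}\br u^{-q'H}$, which gives \eqref{eq:occ}. Taking $q'=q$ and using \eqref{eq:q} gives \eqref{eq:occ2}.
\end{proof}

Let $A^i(s,t)$ be the contribution to $\int_s^tF^i$ of the terms with $|X^{ij}|\le\ell$. The next lemma is where (A) and (B) need different arguments.

\begin{lem}\label{lem:near}
It is likely that, for all $i$ and $s\le t\le\tau$,
\[
A^i(s,t)\le N^{-c}\min\big\{\br{t-s}^H,\ \delta\br{t-s}^\beta\big\}.
\]
\end{lem}

\begin{proof}
At most $N\fh^{-1}O^i_\ell(s,t)$ windows contribute to $A^i(s,t)$. We estimate the contribution of one window $J_k$.

\emph{Case \textup{(B)}.} At time $k\fh$, link two particles if their distance is at most $R_*/n$. By (S4), the component $S$ of $i$ has at most $n$ elements. During $J_k$ the other particles stay at distance at least $R_*/(2n)$ from $S$, so they exert a force $\prec1$.

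Measure lengths in units of $r_N$, and time from $k\fh$ in units of $r_N^{1/H}$. The window then has length at most $U=N^{\gamma/H}$. The particles of $S$ solve \eqref{eq:cluster}, driven by an fBm and an extra force $|e|\prec r_N^{1/H-1}$. By \eqref{eq:gamma}, $|e|\le U^{-2}$. We apply Lemma~\ref{lem:escape} to every deterministic set of at most $n$ indices. In doing so we set $e=0$ after the window, and also if the set is not a component. It is thus likely that every window contributes at most $Cr_NU^{H'}\le N^{-c}\ell$.

Now use \eqref{eq:occ} with $q'=1/H$, and $N\ell^{d-1/H}\le N\ell^\sigma\le2N^{\gamma\sigma}$. We obtain
\[
A^i(s,t)\prec N^{-c}\ell\,\big(1+N^{\gamma\sigma}\br{t-s}\big).
\]
The claim follows from $\ell=\fh^H$, \eqref{eq:gamma} and \eqref{eq:q}.

\emph{Case \textup{(A)}.} Let $\Gamma(h)$ be the smallest constant such that
\[
\E_s\int_s^tF^i_u\one_{u<\tau}\dd u\le\Gamma(h)(t-s)^H\quad\text{for all $i$ and }0\le t-s\le h.
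\]
Then $\Gamma(2h)\le2\Gamma(h)$, and $\Gamma(0+)=0$ because $K^\varepsilon$ is bounded. We claim that, for a small constant $\gamma_0$ and all $h\le\fh$, the bound $\Gamma(h)\le\gamma_0$ implies $\Gamma(h)\le\gamma_0/2$.

Let $t-s\le h$ and $r\le(t-s)^H$. Cut $[s,t]$ at the times $t-2^{-l}(t-s)$ into at most $C+C\log((t-s)^H/r)$ intervals $I$, on each of which $r+(t-u)^H\ge|I|^H$. Let $\cI$ be as in Lemma~\ref{lem:ball}, for $X^{ij}/\sqrt2$ with its drift stopped at $\tau$. Applying \eqref{eq:khas} on each interval gives, for fixed $C_1$ and small $\gamma_0$,
\[
\E_se^{C_1\cI}\le C\big((t-s)^H/r\big)^{CC_1\gamma_0}.
\]
Combine this with Lemma~\ref{lem:ball}, for an exponent in $(a,d)$, by H\"older's inequality. If $\gamma_0$ is small, we obtain some $a'>a$ with
\begin{equation}\label{eq:crit}
\PP_s(|X^{ij}_t|\le r,\ t<\tau)\le C\big(r/(t-s)^H\big)^{a'}.
\end{equation}
Consequently $\E_s[|X^{ij}_t|^{-a}\one_{t<\tau}]\le C(t-s)^{-aH}$.

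At time $s<\tau$, at most $n$ particles lie within $R_*/2$ of $X^i$. The others contribute $\prec1$ to $F^i$ on $[s,t\wedge\tau)$. Since $1-aH\ge H$, we get $\Gamma(h)\prec N^{-1}+\fh^{1-H}$. This proves the claim for large $N$, uniformly in $\varepsilon$.

Induction along $h=2^{-l}\fh$ now gives $\Gamma(\fh)\le\gamma_0$, so \eqref{eq:crit} holds for $t-s\le\fh$. By \eqref{eq:khas}, it is likely that every window contributes $\prec N^{-1}\fh^{1-aH}$ to $A^i$. Using \eqref{eq:occ} with $q'=a$,
\[
A^i(s,t)\prec\ell^{-a}O^i_\ell(s,t)\prec N^{-1}\br{t-s}^H.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:limit}
If $\sigma<0$, the argument for $\Gamma$ works without $\tau$, by applying \eqref{eq:crit} to all $j$. It gives $\Gamma(h)\le Ch^{|\sigma|H}$ for small $h$, uniformly in $\varepsilon$. Then \eqref{eq:khas} gives tightness as $\varepsilon\to0$, and \eqref{eq:crit} makes the forces uniformly integrable on $[0,T]\times\Omega$. Every limit is therefore a weak solution of \eqref{eq:IPS} with $\varepsilon=0$.
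\end{rem}

\subsection{Improving (S3) and (S4)}

Put $\ell_2=N^{-1/(2d)}$. It is likely that
\begin{equation}\label{eq:count}
\#\{j:|\bar X^j_t-x|\le R\}\le CNR^p\qquad\text{for all }t\le T,\ x\in\R^d,\ R\ge\ell_2.
\end{equation}
Indeed, it suffices to consider dyadic $R\le1$, times in $\fh\mathbb N$, and balls centred at one of the points. Then \eqref{eq:twin} and Chernoff's bound apply, since $NR^p\ge N^{1/2}$.

\begin{lem}\label{lem:close}
With probability at least $1-CN^{-m}$, the following hold on $[0,\tau]$: condition \textup{(S3)} with half its right-hand side, and condition \textup{(S4)}.
\end{lem}

\begin{proof}
By (S2) and $\delta\le N^{-1/d}$, the bound \eqref{eq:count} also holds for the points $X^j_t$ when $t\le\tau$. So distances above $\ell_2$ contribute at most $C$ to $F^i$. For distances in $[\ell,\ell_2]$, use \eqref{eq:occ} with $q'=a\wedge(H^{-1}-1)$:
\[
\sum_{\ell\le r\le2\ell_2}r^{-a}O^i_r(s,t)\prec\ell_2\br{t-s}+N^{-1}\ell^{-\sigma_+}\br{t-s}^H.
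\]
With Lemma~\ref{lem:near}, it is likely that $\int_s^tF^i\le C\br{t-s}+N^{-c}\br{t-s}^H$. For $t-s\le h_*$ this is at most $CN^{-2\kappa}\br{t-s}^H$.

For (S4), fix $n+1$ particles and project their positions orthogonally to the diagonal of $(\R^d)^{n+1}$. The projected noise is an fBm in $\R^{nd}$, and the projected initial law has a bounded density. Apply \eqref{eq:ball} with exponent $pn$ and $h=h_*$, using \eqref{eq:I}. The probability that the diameter is at most $2R_*$ at a given time $t$, and that $t=0$ or $t<\tau$, is at most
\[
C(R_*/h_*^H)^{pn}=CN^{-(1+\kappa)n}.
\]
The sum over all sets of particles and all $t\in\fh\mathbb N\cap[0,T]$ is at most $CN^{-m}$. Within a window the diameter changes by at most $2N^{-c}R_*$.
\end{proof}

\section{Stability and propagation of chaos}\label{sec:main}

\subsection{The source terms}

Let $\ell_1$ be a dyadic number comparable to $N^{-C_2\kappa}\delta$. By Lemma~\ref{lem:near} and \eqref{eq:occ2}, distances below $2\ell_1$ contribute $\prec(N^{-c}\delta+\ell_1)\br{t-s}^\beta$ to $\int_s^tF^i$, for $t\le\tau$. By \eqref{eq:twin}, they contribute at most $C\ell_1^{p-a}\prec\ell_1$ to $K*\bar\mu_t$. The losses here do not depend on $C_2$, and we fix $C_2$ large enough to absorb them.

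For a small dyadic constant $r_0$, put $K_>=(1-\chi(\cdot/r_0))K$. Then $K^{\ell_1}=\sum_{\ell_1\le r<r_0}K_r+K_>$, and
\begin{equation}\label{eq:dec}
\psi^i=\Psi^i+\cZ^i+\sum_{\ell_1\le r<r_0}I^{i,r}+I^{i,>},
\end{equation}
where
\begin{align*}
\cZ^i_t&=\frac1{N-1}\sum_j\int_0^t\big[K^{\ell_1}(\bar X^{ij}_u)-(K^{\ell_1}*\bar\mu_u)(\bar X^i_u)\big]\dd u,\\
I^{i,r}_t&=\frac1{N-1}\sum_j\int_0^t\big[K_r(X^{ij}_u)-K_r(\bar X^{ij}_u)\big]\dd u.
\end{align*}
The term $I^{i,>}$ is defined likewise with $K_>$. The term $\Psi^i$ collects the two short-range contributions. By the choice of $C_2$, it is likely that $\|\Psi^i\|_\tau\le C\delta$ for all $i$.

\begin{lem}\label{lem:source}
For every $k$, we have $\big\|\,\|\cZ^i\|_T\big\|_{L^k_\omega}\le C_k\delta$.
\end{lem}

\begin{proof}
We may take $k$ large. Condition on $\bar X^i$, so that the summands are i.i.d.\ and centred. Let $Z=\int_s^t|K_r(\bar X^{ij}_u)|\dd u$ with $\ell_1\le r\le1$. By \eqref{eq:twin}, $\E Z\le Cr^{p-a}(t-s)$, and \eqref{eq:khas} applies with $b=Cr^{q-a}(t-s)^{2\beta}$. By Rosenthal's inequality, the scale $r$ contributes to $\|\cZ^i_{s,t}\|_{L^k_\omega}$ at most
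\[
C\big(N^{-1/2}r^{(p+q-2a)/2}+N^{1/k-1}r^{q-a}\big)(t-s)^{2\beta}.
\]
Put $b_0=a+1-q$. Then $\nu b_0\le1-c_0$, by \eqref{eq:q} and $\ell\le\delta$. Since $p+q-2a\ge2-b_0-\kappa$, the first term is at most
\[
N^{-1/2}r^{1-1/(2\nu)+c}=\delta\,(\delta/r)^{1/(2\nu)-1}r^c.
\]
Its sum over $r\ge\ell_1$ is at most $C\delta$, because $\nu\le1/2$ and $\delta\prec\ell_1$. The second term is at most $N^{1/k}\max\{N^{-1},N^{-c_0}\ell_1\}\le N^{-c}\delta$. The remaining bounded part of the kernel contributes $CN^{-1/2}(t-s)$. Kolmogorov's criterion concludes the proof.
\end{proof}

\subsection{Stability at one scale}

For $k\ge2$ and a family of paths $(f^i)_{i\le N}$, write $|f|_{k,t}=(N^{-1}\sum_i\|f^i\|_t^k)^{1/k}$.

\begin{lem}\label{lem:stab}
It is likely that, for all dyadic $r\in[\ell_1,1]$ and all $t\le\tau$,
\[
|I^{\cdot,r}|_{k,t}\le Cr^c|\psi|_{k,t}+N^{-c}\delta.
\]
\end{lem}

\begin{proof}
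Let $R=r^{1-\omega}$ and $h=R^{1/H}\ge\fh$. Since $H<1$ and $q<1/H$, we can fix $\omega>0$ so small that
\begin{equation}\label{eq:omega}
r/R+h/r\le2r^c,\qquad h(R/r)^{a+1}\le r^q.
\end{equation}
For $u$ in the block $[lh,(l+1)h)$, put $u^-=(l-1)_+h$ and
\[
G^{ij}_u=K_r(\bar X^{ij}_u+\psi^{ij}_{u^-})-K_r(\bar X^{ij}_u).
\]
Before $\tau$ we have $|\psi^i|\prec r$, and $\psi_0=0$. By \eqref{eq:static}, there is $R'\prec R$ such that $G^{ij}_u=\iota^{ij}_uG^{ij}_u$ for $u<\tau$, where
\[
\iota^{ij}_u=\one\{0<u^-<\tau,\ |X^{ij}_{u^-}|\le R'\}.
\]
If $\iota^{ij}_u=1$, then $|X^{ij}|\prec R$ on $[u^--h,u^-]$. So \eqref{eq:occ2} gives
\begin{equation}\label{eq:iota}
N^{-1}\sum_j\int_s^{s'}\iota^{ij}_u\dd u\prec R^{a+1}(s'-s)^{2\beta}.
\end{equation}
This is immediate for $s'-s\ge h$. For shorter intervals it follows because $\iota^{ij}$ is constant on blocks.

Let $\E^i_s$ denote conditioning on $\cF_s\vee\cF^i_T$. On $[0,\tau]$ we split $I^{i,r}=I^i_1+I^i_2+I^i_3$, with respective integrands
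\[
K_r(X^{ij}_u)-K_r(\bar X^{ij}_u+\psi^{ij}_{u^-}),\qquad
\iota^{ij}_u\,\E^i_{u^-}G^{ij}_u,\qquad
\iota^{ij}_u\big(G^{ij}_u-\E^i_{u^-}G^{ij}_u\big).
\]

\emph{The term $I_3$.} Fix $s<s'\le T$ and split the increment of $I_3^i$ according to the block $l$ and the index $j$. The filtrations $\FF^j$ are independent. So, for $l$ of fixed parity, the terms are martingale differences in the lexicographic order of $(l,j)$. The integrand is $\prec r^{-a-1}\delta\,\iota^{ij}$. By \eqref{eq:iota}, \eqref{eq:omega} and \eqref{eq:q}, it is likely that the sum of their squares is
\[
\prec\delta^2N^{-1}r^{-2a-2}hR^{a+1}(s'-s)^{2\beta}\le\delta^2N^{-c_0}(s'-s)^{2\beta}.
\]
Moreover, $I_3^i$ is always Lipschitz with a constant polynomial in $N$. Burkholder's inequality and a union bound over a polynomially fine grid show that $\|I^i_3\|_T\le N^{-c}\delta$ is likely.

\emph{The integrands of $I_1$ and $I_2$.} Write $D^i=\|\psi^i\|_t$. For $u\le t$, the integrand of $I^i_1$ is at most
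\begin{equation}\label{eq:I1}
Ch^\beta r^{-a-1}(D^i+D^j)\,\one\{|\bar X^{ij}_u|\le4r+CN^\kappa\delta\}.
\end{equation}
For $I_2$, let $\xi^j_u=\bar X^j_{u^-}+\E_{u^-}W^j_{u^-,u}$. Then $\bar X^j_u=\xi^j_u+\mathcal N+O(h)$. Here $\mathcal N$ is independent of $\cF_{u^-}\vee\cF^i_T$ and has a Gaussian density $g$ of width comparable to $R$. For every $z$,
\begin{align*}
|\E^i_{u^-}\nabla K_r(z-\mathcal N+O(h))|&\le|K_r*\nabla g|(z)+Chr^{-a-2}\,\PP(|z-\mathcal N|\le Cr)\\
&\le C(r/R+h/r)\,r^{d-a-1}R^{-d}e^{-|z|/R}.
\end{align*}
Now use $G^{ij}_u=\int_0^1\nabla K_r(\bar X^{ij}_u+\lambda\psi^{ij}_{u^-})\psi^{ij}_{u^-}\dd\lambda$ and $a+1\le d$. The integrand of $I^i_2$ is at most
\begin{equation}\label{eq:I2}
Cr^cR^{-a-1}(D^i+D^j)\,\iota^{ij}_u\exp\big(-(|\bar X^i_u-\xi^j_u|-CN^\kappa\delta)_+/R\big).
\end{equation}

\emph{Scales $r\le\ell_2$.} Insert $D^i\le N^\kappa\delta$ into \eqref{eq:I1} and \eqref{eq:I2}, and use \eqref{eq:occ2} and \eqref{eq:iota}. This gives $\|I^i_1\|_t+\|I^i_2\|_t\prec r^c\delta\le N^{-c}\delta$.

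\emph{Scales $r>\ell_2$.} Now $N^\kappa\delta\le r$. Both integrands are at most $Cr^c(D^i+D^j)b^{ij}_u$, where
\[
b^{ij}_u=r^{-a-1}\one\{|\bar X^{ij}_u|\le Cr\}+R^{-a-1}e^{-|\bar X^i_u-\xi^j_u|/R}.
\]
For radii $\tilde R\ge R$, independence of $\mathcal N$ gives $\PP(|\xi^j_u-x|\le\tilde R)\le C\,\PP(|\bar X^j_u-x|\le C\tilde R)$. So \eqref{eq:count} holds for the i.i.d.\ points $\xi^j_u$ at these radii, with the same proof. Hence all row and column sums of $(b^{ij}_u/N)$ are at most $C(r^{p-a-1}+R^{p-a-1})\le Cr^{-\kappa}$. By Schur's test this matrix has norm at most $Cr^{-\kappa}$ on $\ell^k$. Finally, since $\beta\le1/2$,
\begin{equation}\label{eq:holder}
\Big\|\int_0^\cdot f\Big\|_t\le C\Big(\int_0^t|f|^k\Big)^{1/k}.
\end{equation}
We conclude that $|I_1|_{k,t}+|I_2|_{k,t}\le Cr^{c-\kappa}|\psi|_{k,t}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Part i) was proved in Section~\ref{sec:apriori}, and existence in ii) is Lemma~\ref{lem:MKV}.

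\emph{Part iii).} Choose $r_0$ so that the constants of Lemma~\ref{lem:stab} satisfy $\sum_{r<r_0}Cr^c\le1/2$. The kernel $K_>$ is Lipschitz. By \eqref{eq:dec} and \eqref{eq:holder}, it is likely that for all $t\le\tau$
\[
|\psi|_{k,t}\le C\delta+|\cZ|_{k,T}+\tfrac12|\psi|_{k,t}+C\Big(\int_0^t|\psi|_{k,u}^k\dd u\Big)^{1/k}.
\]
Gr\"onwall's lemma gives $|\psi|_{k,\tau}\le C_k(\delta+|\cZ|_{k,T})$ on this event. Outside it, (S2) still gives $|\psi|_{k,\tau}\le N^\kappa\delta$. By Lemma~\ref{lem:source} and exchangeability,
\begin{equation}\label{eq:final}
\E\|\psi^1\|_\tau^k\le C_k\delta^k\qquad\text{for every }k.
\end{equation}
It is thus likely that (S2) holds at time $\tau$ with half its right-hand side. The same is true of (S1), by Gaussian tails. With Lemma~\ref{lem:close} and continuity, we get
\begin{equation}\label{eq:tau}
\PP(\tau<T)\le CN^{-m}.
\end{equation}
Together, \eqref{eq:final} and \eqref{eq:tau} prove \eqref{eq:poc}.

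By \eqref{eq:poc}, it suffices to prove \eqref{eq:mfc} for the empirical measure of the $\bar X^i$. This follows from Rosenthal's inequality and Kolmogorov's criterion, since $\|\bar X_{s,t}\|_{L^k_\omega}\le C_k(t-s)^H$.

\emph{Uniqueness in ii).} The process $X^1$ is a fixed function of the data $(X^j_0,W^j)_j$. By \eqref{eq:poc}, every regular solution $\bar X^1$ is its limit in probability.

\emph{Part iv).} Fix an admissible $\nu$, take $m>d/\sigma$ in \eqref{eq:tau}, and fix the corresponding $n$. Let $\fd_*=\fd_*(2)$ be valid in Lemma~\ref{lem:path} for all cluster sizes up to $n$. Partitioning $\R^d$ into cubes and using the Cauchy--Schwarz inequality gives
\[
\PP(|X^{12}_0|\le\fd_*r_N/4)\ge cr_N^d.
\]
Rescale the component of particle $1$ at time $0$ as in Lemma~\ref{lem:near}. Given the initial data, if this component has at most $n$ elements, its rescaled noise has $H'$-H\"older seminorm at most $\fd_*/8$ on $[0,1]$ with probability at least $c$. So these two events and $\{\tau=T\}$ occur together with probability at least $cr_N^d$.

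On their intersection, at time $r_N^{1/H}$, Lemma~\ref{lem:path} gives $|X^{12}|\ge\fd_*r_N$. At the same time $|\bar X^{12}|\le\fd_*r_N/2+Cr_N^{1/H}$. By exchangeability, for every $k$,
\[
\Big\|1\wedge\sup_{t\le T}|\psi^1_t|\Big\|_{L^k_\omega}\ge c\,r_N^{1+d/k}.
\]
This excludes every exponent greater than $1/\sigma$ once $k$ is large.\qed

\section{Point vortices}\label{sec:vortex}

We now work under the assumptions of Theorem~\ref{thm:vortex}.

\subsection{Lagrangian coordinates}

Let $u_t=K*\bar\mu_t$, and let $\Phi_t(y,w)$ be the flow of $u$ with additive path $w$. It preserves area, so $\bar\mu_t$ has density $\rho_t=\E[\rho_0\circ\Phi_t(\cdot,W)^{-1}]\le\|\rho_0\|_\infty$. The usual logarithmic estimate for the Biot--Savart law gives
\[
\|\nabla u_t\|_\infty\le C\log(2+\|\nabla\rho_t\|_\infty)\le C\Big(1+\int_0^t\|\nabla u_s\|_\infty\dd s\Big).
\]
For $k=2$ and then $k=3$, we have $\|\nabla^ku_t\|_\infty\le C(1+\|\nabla^k\rho_t\|_\infty)\le C(1+\int_0^t\|\nabla^ku_s\|_\infty\dd s)$. These bounds hold uniformly for the approximations in Lemma~\ref{lem:MKV}. So there is a regular solution with $u\in L^\infty([0,T];W^{3,\infty})$. For this solution $\nabla\Phi_t$, its inverse and $\nabla^2\Phi_t$ are bounded, uniformly in $w$.

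Write $z=(y,w)$ and $x_t=\Phi_t(z)$, and let $\pi$ be the law of $(X_0,W)$. Under $\pi$, conditionally on $w$, the point $x_t$ has density at most $\|\rho_0\|_\infty$. For a smooth bounded divergence-free kernel $G$, define
\begin{align*}
b^G_t(z,z')&=\nabla\Phi_t(z)^{-1}\big[G(x_t-x_t')-(G*\bar\mu_t)(x_t)\big],\\
\phi^G_t(z,z')&=-\nabla\log\rho_0(y)\cdot b^G_t(z,z').
\end{align*}
The field $b^G_t$ has mean zero in $z'$. It is divergence-free in $y$, since $\Phi_t$ preserves area. Hence $\phi^G_t$ is \emph{degenerate}: its $\pi$-mean in each variable vanishes. For degenerate $\phi$, orthogonality gives
\begin{equation}\label{eq:U}
\|\cU[\phi]\|_{L^2(\pi^{\otimes N})}\le2\|\phi\|_{L^2(\pi^{\otimes2})},\qquad\cU[\phi]:=\frac1{N-1}\sum_{i\ne j}\phi(z_i,z_j).
\end{equation}

Define $Z^i_t=(Y^i_t,W^i)$ by $X^i_t=\Phi_t(Z^i_t)$. With $b=b^{K^\varepsilon}$, system \eqref{eq:IPS} becomes
\begin{equation}\label{eq:Y}
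\dot Y^i_t=\frac1{N-1}\sum_jb_t(Z^i_t,Z^j_t)+e_t(Z^i_t),\qquad|e_t|\le C\varepsilon\le C/N.
\end{equation}
For fixed noise paths, this flow preserves Lebesgue measure on $\R^{2N}$.

Start \eqref{eq:Y} at a time $s$ with $Z_s\sim\pi^{\otimes N}$. Define
\[
L_{s,t}=\sum_i\log\frac{\rho_0(Y^i_s)}{\rho_0(Y^i_t)},\qquad\tau_M=T\wedge\inf\{t\ge s:L_{s,t}\ge M\}.
\]
Then $\partial_tL_{s,t}=\cU[\phi_t^{K^\varepsilon}](Z_t)+O(1)$. On $\{t\le\tau_M\}$ we have $\prod_i\rho_0(Y^i_s)\le e^M\prod_i\rho_0(Y^i_t)$. The change of variables $Y_s\mapsto Y_t$ therefore gives
\begin{equation}\label{eq:dom}
\E\big[f(Z_t)\one_{t\le\tau_M}\big]\le e^M\int f\dd\pi^{\otimes N}\qquad\text{for all }f\ge0.
\end{equation}

\subsection{Small scales}

\begin{lem}\label{lem:small}
Let $\phi^r=\phi^G$ with $G=\chi_rK^\varepsilon$. There is $c_4>0$ such that, for all $r\le1$, all $M\ge1$ and every random time $\zeta\in[s,\tau_M]$,
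\[
\E\Big|\int_s^\zeta\cU[\phi^r_t](Z_t)\dd t\Big|\le Ce^Mr^{c_4}.
\]
\end{lem}

\begin{proof}
All norms are taken with respect to powers of $\pi$. Let $\one_t$ be the indicator of $\{|x_t-x_t'|\le4r\}$. Then
\[
|\phi^r_t|\le C(r^{-1}\one_t+r),\qquad|\nabla_{y,y'}\phi^r_t|\le C(r^{-2}\one_t+1),\qquad|b_t|\le C(1+|x_t-x_t'|^{-1}).
\]
Fix $\alpha\in(1,1/H)$ and put $h=r^\alpha$ and $t_l=s+lh$. For $t\in[t_l,t_{l+1}]\subset[s,T]$, define the degenerate kernel $V_t=\int_t^{t_{l+1}}\phi^r_v\dd v$, and let $\Upsilon_t(z,z')=\nabla_y[V_t(z,z')+V_t(z',z)]$. Differentiating $\cU[V_t](Z_t)$ gives
\begin{equation}\label{eq:corr}
\int_{t_l}^{t_{l+1}}\cU[\phi^r_t](Z_t)\dd t=\cU[V_{t_l}](Z_{t_l})+\int_{t_l}^{t_{l+1}}\frac1{N-1}\sum_{i\ne j}\Upsilon_t(Z^i_t,Z^j_t)\cdot\dot Y^i_t\dd t.
\end{equation}

\emph{The boundary term.} If $|v-v'|\le h$ and $\one_v\one_{v'}=1$, then $|w_{v,v'}-w'_{v,v'}|\le Cr$, since $u$ is bounded and $h\le r$. This event for the noises has probability at most $Cr|v-v'|^{-H}$. Given the noises, $\one_v=1$ has probability at most $Cr^2$. Hence $\|\phi^r_v\phi^r_{v'}\|_1\le Cr|v-v'|^{-H}$, and
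\[
\|V_t\|_2\le Ch\,r^{(1-\alpha H)/2}.
\]

\emph{The integral term.} Insert \eqref{eq:Y}. We claim that the integrand, as a function of $Z_t$, has $L^1$ norm at most $Ch/r$. We have $\|\Upsilon_t\|_2\le Ch/r$, which handles the term with $e_t$. What remains is
\[
\frac1{(N-1)^2}\sum_i\sum_{j,k\ne i}\Theta(z_i,z_j,z_k),\qquad\Theta(z,z',z'')=\Upsilon_t(z,z')\cdot b_t(z,z'').
\]

Consider first the terms with $j=k$. Given $w$ and $z'$, the condition $\one_v=1$ confines $x_t$ to a set of area $Cr^2$. The integral of $|x_t-x_t'|^{-1}$ over such a set is at most $Cr$. So $\|\Upsilon_t\cdot b_t\|_1\le Ch/r$.

For $j\ne k$, write $\Theta=\bar\Theta+\Theta^0$, where $\bar\Theta$ is the mean in the first variable. Both parts are degenerate. By Schur's test, $|b_t|$ is the kernel of a bounded operator on $L^2(\pi)$. Thus $\|\bar\Theta\|_2\le Ch/r$, and \eqref{eq:U} applies to this part. Also $\|\Theta^0\|_{3/2}\le Ch/r$, because $\sup_z\|b_t(z,\cdot)\|_{3/2}\le C$.

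The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum d_l|^{3/2}\le2\sum\E|d_l|^{3/2}$ for martingale differences $d_l$. Apply it three times, for each ordering of $i,j,k$. The sum of $\Theta^0$ over distinct indices then has $L^{3/2}$ norm at most $C(N^3)^{2/3}h/r$. This proves the claim.

\emph{Conclusion.} Sum \eqref{eq:corr} over the complete intervals before $\zeta$, and use \eqref{eq:dom} and \eqref{eq:U}. They contribute at most $Ce^M(r^{(1-\alpha H)/2}+r^{\alpha-1})$. Since $\|\phi^r_t\|_2\le C$, the last incomplete interval contributes at most $C(he^M)^{1/2}$, by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The likelihood ratio is tight}

\begin{lem}\label{lem:tight}
We have $\lim_{M\to\infty}\limsup_{N\to\infty}\PP(\sup_{t\le T}L_{0,t}\ge M)=0$.
\end{lem}

\begin{proof}
Start at any $s$ with $Z_s\sim\pi^{\otimes N}$. Choose a dyadic $r_0$ with $r_0^{c_4}$ comparable to $e^{-2M}$. Let $\phi^>$ correspond to $G=(1-\chi(\cdot/r_0))K$. For large $N$ we have $\phi^{K^\varepsilon}=\phi^>+\sum_{r<r_0}\phi^r$.

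We use the limit theorem for degenerate $U$-statistics \cite[Section 5.5.2]{Sf}. Under $\pi^{\otimes N}$, the variable $\cU[\phi^>_t]$ converges in law to $Q=\sum_k\lambda_k(g_k^2-1)$. Here the $g_k$ are independent standard Gaussians, and the $\lambda_k$ are the eigenvalues of the symmetrized kernel.

Now $|\phi_t^>|\le C+C(r_0+|x_t-x_t'|)^{-1}$. So $\max_k|\lambda_k|\le C$ by Schur's test, and $\sum_k\lambda_k^2\le C\log(2/r_0)\le CM$, with constants independent of $M$. It follows that $\E e^{cQ}\le e^{CM}$. By \eqref{eq:U}, the variables $\cU[\phi_t^>]$ are bounded in $L^2$. Hence there is $\Lambda$, independent of $M$ and $t$, with
\[
\lim_{N\to\infty}\int\big(\cU[\phi^>_t]-\Lambda M\big)_+\dd\pi^{\otimes N}=\E(Q-\Lambda M)_+\le Ce^{-2M}.
\]

Let $T_0=1/(4\Lambda)$ and $\zeta=\tau_M\wedge(s+T_0)$. By \eqref{eq:dom}, dominated convergence in $t$, and Lemma~\ref{lem:small},
\[
L_{s,\zeta}\le C+M/4+\mathcal R,\qquad\limsup_{N\to\infty}\E|\mathcal R|\le Ce^{-M}.
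\]
This proves the statement on intervals of length $T_0$, from any starting time $s$.

Finally, $L_{0,t}=L_{0,s}+L_{s,t}$. By \eqref{eq:dom}, with all suprema restricted to $[0,T]$,
\[
\PP\Big(\sup_{t\le s+T_0}L_{0,t}\ge M_1+M_2\Big)\le\PP\Big(\sup_{t\le s}L_{0,t}\ge M_1\Big)+e^{M_1}\pi^{\otimes N}\Big(\sup_{s\le t\le s+T_0}L_{s,t}\ge M_2\Big).
\]
Let $N$, then $M_2$, then $M_1$ tend to infinity. Induction over $s\in T_0\mathbb N$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vortex}}

Take $s=0$. By Lemma~\ref{lem:tight}, choose $M$ with $\PP(\tau_M<T)\le\eta/2$ for all large $N$. Part i) follows from \eqref{eq:dom} and Chebyshev's inequality.

For ii), note that $\bar X^1_t=\Phi_t(Y^1_0,W^1)$. So $\sup_{t\le T}|X^1_t-\bar X^1_t|\le C\int_0^T|\dot Y^1_t|\dd t$. Split the kernel in \eqref{eq:Y} at distance $N^{-1/2}$. Under $\pi^{\otimes N}$, the inner part has $L^1$ norm at most $CN^{-1/2}$, and the outer part has variance at most $CN^{-1}\log N$. Now use \eqref{eq:dom} and Markov's inequality.

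It remains to remove the cutoff when $H>1/2$. Fix $\lambda\in(0,1)$ with $1+2\lambda<2H$, and take $\varepsilon=N^{-C_3}$ with $C_3$ large. We show that, with probability tending to one, no pair comes within $2\varepsilon$. The regularized solution then solves the system without cutoff. By Lemma~\ref{lem:tight}, it suffices to work before $\tau_M$, for fixed $M$.

Use a time grid $(t_l)$ of mesh $h=\varepsilon^{(1+2\lambda)/H}$. It is likely that every $W^{ij}$ oscillates by at most $\varepsilon^{1+\lambda}$ on each grid interval. By \eqref{eq:dom}, the probability that some pair is within $5\varepsilon$ at a grid time is at most $Ce^MN^2\varepsilon^2/h$.

Suppose that neither exception occurs and that $|X^{ij}|$ reaches $2\varepsilon$ in $[t_l,t_{l+1}]$. Then the modulus of $P_t=X^{ij}_t-W^{ij}_{t_l,t}$ crosses from $4\varepsilon$ to $3\varepsilon$. During the crossing $2\varepsilon\le|X^{ij}|\le5\varepsilon$. Since $K(x)\cdot x=0$,
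\[
\big|\partial_t|P_t|\big|\le C\varepsilon^{\lambda-1}+\frac CN\sum_{k\ne i,j}\big(|X^{ik}_t|^{-1}+|X^{jk}_t|^{-1}\big).
\]
By \eqref{eq:dom}, the integral of the right-hand side over $\{t\le\tau_M:|X^{ij}_t|\le5\varepsilon\}$ has expectation at most $Ce^M\varepsilon^{1+\lambda}$. A crossing makes this integral at least $\varepsilon$. So a crossing occurs for some pair with probability at most $Ce^MN^2\varepsilon^\lambda$. Both probabilities tend to zero if $C_3$ is large.\qed

\end{document}
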